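\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\E{\mathcal E}
\def\G{\mathcal G}
\def\NF{\mathcal N}
\def\W{\mathcal W}
\def\e{\varepsilon}
\def\Id{\mathrm{Id}}
\def\osc{\operatorname{osc}}
\def\dv{\operatorname{div}}
\def\QED{\hfill$\square$}

\begin{document}

\title[Rigidity for partially hyperbolic automorphisms]
{Lyapunov spectrum rigidity for toral automorphisms with center of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an irreducible ergodic automorphism of a torus with center of any positive dimension, and let $f$ be a volume-preserving perturbation of $L$ which is small in $C^N$ for a large $N$. We prove that $f$ is topologically conjugate to $L$ if and only if its center Lyapunov exponents coincide on a set of positive volume. If all Lyapunov exponents of $f$ equal those of $L$, then the conjugacy is smooth. Both statements fail for every reducible ergodic automorphism with nontrivial center.
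\end{abstract}

\maketitle

\section{Introduction and Statements of Results}

A matrix $L\in GL(d,\Z)$ defines an automorphism of $\T^d=\R^d/\Z^d$, which is ergodic exactly when no eigenvalue is a root of unity. We call $L$ {\em irreducible} if its characteristic polynomial is irreducible over $\Q$. The eigenvalues of modulus less than, equal to, and greater than one give the splitting $\R^d=E^s\oplus E^c\oplus E^u$. The problem of Lyapunov spectrum rigidity asks whether a volume-preserving perturbation with the same Lyapunov exponents as $L$ must be smoothly conjugate to $L$.

For Anosov automorphisms, where $E^c=0$, positive answers were given by Saghin and Yang \cite{SY} and by Gogolev, Kalinin, and Sadovskaya \cite{GKS20}, and on nilmanifolds by DeWitt \cite{DeW}. For recent results on the related problem of periodic data see \cite{KS,W}. In all these works structural stability supplies a conjugacy, and the question concerns its regularity.

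If $E^c\ne 0$, there may be no conjugacy at all, and it has to be produced from the exponents. This has been done for two-dimensional center.
\vskip.2cm
\noindent\cite[Theorem 1.5]{GKS20} {\it Suppose that all powers of $L$ are irreducible, $\dim E^c=2$, and the remaining eigenvalues are real. Then every $C^{22}$-small volume-preserving perturbation with the Lyapunov exponents of $L$ is $C^{1+\text{H\"older}}$ conjugate to $L$. For $d>4$, smallness in $C^5$ suffices.}
\vskip.2cm

The proof rests on two results about the plane. One is the dichotomy of Rodriguez Hertz \cite{RH} between accessibility and conjugacy to $L$; see \cite{AU} for a recent extension of that work, still with $\dim E^c=2$. The other is the theorem of Avila and Viana \cite{AV} that an accessible perturbation has two distinct center exponents. Neither applies, for example, to the companion matrix of a Salem polynomial of degree $d\ge6$, which has $\dim E^c=d-2$.

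Our main result removes the restriction on the center, together with all other restrictions on the spectrum. Perturbations are not assumed to be ergodic, so by the Lyapunov exponents with respect to the volume we mean the averages of the ordered pointwise exponents. The invariant volume can be any smooth one.

\begin{theorem}\label{main}
Let $L$ be an irreducible ergodic automorphism of $\T^d$ with $E^c\ne0$. There is $N=N(L)$ with the following property. If a volume-preserving diffeomorphism $f$ is sufficiently $C^N$-close to $L$ and its Lyapunov exponents with respect to the volume equal those of $L$, then $f$ is $C^{1+\text{H\"older}}$ conjugate to $L$. If $f$ is $C^\infty$, then so is the conjugacy.
\end{theorem}

The existence of the conjugacy depends only on the center exponents. The foliations $W^s$ and $W^u$ of $f$ are {\em jointly integrable} if $W^s_{loc}(y)$ meets $W^u_{loc}(z)$ whenever $y\in W^u_{loc}(x)$ and $z\in W^s_{loc}(x)$ are close enough to $x$.

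\begin{theorem}\label{center}
Let $L$ be as in Theorem \ref{main}. There is $N=N(L)$ such that for every volume-preserving diffeomorphism $f$ sufficiently $C^N$-close to $L$ the following are equivalent.
\begin{enumerate}
\item The center Lyapunov exponents of $f$ coincide on a set of positive volume.
\item All center Lyapunov exponents of $f$ vanish at every point.
\item The foliations $W^s$ and $W^u$ are jointly integrable.
\item $f$ is topologically conjugate to $L$.
\item $f$ is conjugate to $L$ by a bi-H\"older homeomorphism which is a uniformly $C^3$ diffeomorphism along the center leaves.
\end{enumerate}
\end{theorem}

Irreducibility is necessary in both theorems. Thus they determine exactly which ergodic automorphisms with $E^c\neq 0$ have locally rigid Lyapunov spectrum.

\begin{proposition}\label{reducible}
Let $L$ be a reducible ergodic automorphism with $E^c\ne 0$. Then there are arbitrarily $C^\infty$-small volume-preserving perturbations of $L$ which have the Lyapunov exponents of $L$ and are not topologically conjugate to $L$.
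\end{proposition}

By \cite[Corollary 1.5]{GKS23}, a $C^\infty$ symplectic $C^1$-small perturbation of an irreducible ergodic symplectic $L$ is $C^\infty$ conjugate to $L$ once it is bi-H\"older conjugate. Its center spectrum is symmetric about zero. Hence Theorem \ref{center} has the following consequence, which for two-dimensional center and irreducible powers is in \cite{AV,GKS23}.

\begin{corollary}
Let $L$ be as in Theorem \ref{main} and symplectic, and let $f$ be a $C^\infty$ symplectic diffeomorphism sufficiently $C^N$-close to $L$. Then either $f$ is $C^\infty$ conjugate to $L$, or at almost every point $f$ has a positive and a negative center Lyapunov exponent.
\end{corollary}

\begin{remark}
Our $N$ is large, so we do not recover the values $5$ and $22$ in the case treated in \cite{GKS20}. We do not know whether the theorems hold for smooth $f$ in a $C^1$ neighborhood of $L$.
\end{remark}

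We do not study accessibility classes. Instead we measure the failure of joint integrability by a number $\kappa$, and show that equal center exponents force $\kappa\le C\kappa^{1+\theta}$ with $\theta>0$. As in \cite{AV}, the exponents enter through the invariance principle. The idea that equal exponents make the obstruction to linearization small of higher order is due to Dolgopyat and Krikorian \cite{DK}, who used it in a KAM scheme for random perturbations of isometries. Our argument needs no KAM scheme.

\section{Definitions, notations, and outline of the proof of Theorem \ref{center}}

\subsection{Definitions and notations}\label{notations}
Until Section \ref{reducible proof}, $L$ is as in Theorem \ref{main}. Its eigenvalues are simple, and $E^s,E^u\ne0$ by Kronecker's theorem. We fix an inner product for which the minimal invariant subspaces of $L$ are orthogonal and $L$ is conformal on each of them. Then $E^c$ is a sum of planes $\Pi_j$ on which $L$ acts by irrational rotations. The projection to $E^*$ is denoted by $\pi^*$.

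An integer $r=r(L)\ge6$ will be chosen at the end of Section \ref{gap proof}, and we put $N=r+2$. The map $f$ lies in a $C^N$ neighborhood of $L$, which we shrink finitely many times. Positive constants $C$ and $c$ may depend on $L$ and $r$, but not on $f$. {\em The exponents $\alpha_0,\alpha,a,\beta,\delta,\delta'$ depend only on $L$.}

We view $n\in\Z^d$ as a linear functional and write $e_n(x)=e^{2\pi i\, n(x)}$. For any $L$-invariant subspace $E\ne0$ we have Katznelson's estimate
\begin{equation}\label{dioph}
\|n|_E\|\ge c\,|n|^{-d},\qquad 0\ne n\in\Z^d.
\end{equation}
Indeed, the integer functionals $n,nL,\dots,nL^{d-1}$ are independent. Computing their determinant in a basis whose first vector is in $E$ gives $1\le C\|n|_E\|\,|n|^{d-1}$. In particular, $E$ is dense in $\T^d$. Moreover, for $0<\rho<1$,
\begin{equation}\label{dense}
\text{a ball of radius $C\rho^{-2d}$ in $E^u$ is $\rho$-dense in $\T^d$.}
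\end{equation}
To see this, average a bump function $w$ of width $\rho$ and integral one over a translate of the $R$-ball in $E^u$. By \eqref{dioph}, the result differs from one by at most $CR^{-1}\sum|\hat w(n)||n|^d\le CR^{-1}\rho^{-2d}$.

We use the same letter for $f$ and for its lift to $\R^d$ close to $L$. The following facts are standard, see \cite{HPS,PSW,RH} and \cite[Section 3]{AU}.
\begin{itemize}
\item[(a)] $f$ is partially hyperbolic, center bunched, and dynamically coherent. For $*=s,c,u,cs,cu$, the leaves of $W^*$ in $\R^d$ are graphs over $E^*$ whose slope tends to zero as $f\to L$. The leaves $W^u(x)$ and $W^{cs}(y)$ meet at exactly one point, and so do $W^s(x)$ and $W^{cu}(y)$. Any $x$ and $y$ are joined by a path of length at most $C|x-y|$ with three legs, lying in $W^u$, $W^s$, and $W^c$.
\item[(b)] The maps $H^u=\lim_{n\to\infty} L^{-n}\pi^uf^n$ and $H^s=\lim_{n\to\infty} L^n\pi^sf^{-n}$ are H\"older and satisfy $H^*\circ f=LH^*$. The differences $H^*-\pi^*$ are $\Z^d$-periodic and tend to zero as $f\to L$. The fibers of $H^u$ are the leaves of $W^{cs}$, and $H^u$ maps each leaf of $W^u$ homeomorphically onto $E^u$. The symmetric statement holds for $H^s$.
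\item[(c)] The leaves are uniformly $C^r$, and $W^u$ and $W^s$ are uniformly $C^r$ foliations inside the leaves of $W^{cu}$ and $W^{cs}$. The bounds do not depend on $f$.
\end{itemize}

For $v\in E^u$, let $T_vx$ be the point of $W^u(x)$ with $H^u(T_vx)=H^u(x)+v$. For $v\in E^s$, define $T_v$ in the same way using $W^s$ and $H^s$. We obtain continuous actions of $E^u$ and of $E^s$ which commute with integer translations and satisfy $fT_v=T_{Lv}f$. Each $T_v$ maps center leaves to center leaves by holonomy. As $f\to L$, it tends uniformly to the translation by $v$.

We parametrize center leaves by $\pi^c$, write $D_c$ for the derivative in this parameter, and set
$$
\|\psi\|_0=\sup|\psi|,\qquad \osc\psi=\sup_{x,y}|\psi(x)-\psi(y)|,\qquad [\psi]_k=\max_{1\le j\le k}\|D_c^j\psi\|_0 .
$$
By {\em interpolation} we mean the inequality $\|D_c^j\psi\|_0\le C(\osc\psi)^{1-j/k}\,[\psi]_k^{j/k}$ for $1\le j\le k$. We have
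\begin{gather}
|T_vx-x|\le C|v|^{\alpha_0}\quad\text{for }|v|\le 1,\label{holder}\\
|\pi^c(T_vx-x)|\le C\log(2+|v|),\qquad [\pi^cT_v]_r\le C(1+|v|)^\gamma,\label{growth}
\end{gather}
where $0<\alpha_0\le1$, and $\gamma>0$ can be taken as small as we wish by shrinking the neighborhood. For the proof, conjugate $T_v$ by an iterate $f^n$ with $|n|\le C(1+|\log|v||)$ to a map $T_{v'}$ with $|v'|$ of order one. Then use that $f-L$ is bounded and that the center $r$-jets of $f^{\pm1}$ are close to those of an isometry.

We need the invariance principle, which goes back to Ledrappier \cite{Le}, in the following form.

\begin{lemma}[Avila, Santamaria, Viana \cite{ASV}]\label{IP}
Let $f$ be a $C^2$ volume-preserving center bunched partially hyperbolic diffeomorphism. Let $\E$ be a continuous invariant sub-bundle such that $Df|_\E$ has continuous invariant linear holonomies along $W^s$ and $W^u$. Suppose that the set $Z$ where the exponents of $Df|_\E$ coincide has positive volume. Then there is a measurable family of measures $\sigma_x$ on the projective spaces $\PP(\E_x)$ such that
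\begin{enumerate}
\item it is defined on a set of full volume saturated by both $W^s$ and $W^u$, and is invariant there under both holonomies;
\item for a.e.\ $x$, the mass of $\sigma_x$ is $1_Z(x)$ and $(Df)_*\sigma_x=\sigma_{fx}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an invariant measure on $\PP(\E)$ which projects to the volume on $Z$. By \cite[Theorem 4.1]{ASV}, its conditional measures are invariant under each holonomy on a subset of full measure in $Z$. Extend them by zero. By the Hopf argument $Z$ is essentially saturated by each foliation, so the resulting section is essentially invariant under each holonomy. By \cite[Theorem D]{ASV}, such a section agrees a.e.\ with one satisfying (1).
\end{proof}

\subsection{Outline of the proof of Theorem \ref{center}}
For $u\in E^u$ and $s\in E^s$, the commutator $g_{u,s}=T_{-s}T_{-u}T_sT_u$ preserves every center leaf. Let
$$
\kappa=\sup\{\,|g_{u,s}x-x| :\ x\in\R^d,\ |u|,|s|\le1\,\}.
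$$
Then $\kappa\to0$ as $f\to L$, and $\kappa=0$ if and only if $W^s$ and $W^u$ are jointly integrable. We put
$$
a=\frac1{16d+8},\qquad \e=\kappa^{a/3},\qquad K=\kappa^{1-2/r}.
$$
First we find a center coordinate which linearizes $f$ and the holonomies up to an error $\e$.

\begin{proposition}\label{coordinate}
There is a continuous map $\phi:\R^d\to E^c$ such that $\phi-\pi^c$ is $\Z^d$-periodic, $[\phi-\pi^c]_3\le1/2$, and each of the functions
$$
\psi=\phi\circ f-L\phi\qquad\text{and}\qquad \psi=\phi\circ T_v-\phi,\quad |v|\le1,
$$
satisfies $\|\psi\|_0+[\psi]_1\le C\e$.
\end{proposition}

Such a $\phi$ is a bi-Lipschitz diffeomorphism from each center leaf onto $E^c$. So by (b),
$$
\Phi=H^s+\phi+H^u
$$
is a homeomorphism which descends to $\T^d$. Next we show that the commutators are H\"older in $(u,s)$ with a constant almost as small as $\kappa$. This is where smoothness of $f$ transverse to the center is essential.

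\begin{proposition}\label{thin}
There is $\alpha=\alpha(L)\in(0,1)$ such that for all $x$ and all $|u|,|s|\le1$,
$$
|g_{u,s}x-x|\le CK\min(|u|,|s|)^\alpha .
$$
\end{proposition}

These two propositions allow us to use Fourier series to prove the main step.

\begin{proposition}\label{gap}
If the center exponents of $f$ coincide on a set of positive volume, then $\kappa=0$.
\end{proposition}

We now deduce Theorem \ref{center}. Suppose that $\kappa=0$. Then $\e=0$, so $H=\Phi$ satisfies $H\circ f=L\circ H$ and $H(T_vx)=H(x)+v$. The map $\phi$ is Lipschitz by (a), so $H$ is H\"older. If $u$ and $s$ are the unstable and stable components of $H(y)-H(x)$, then $T_sT_ux$ lies in $W^c(y)$ within $C|\phi(x)-\phi(y)|$ of $y$. Hence $H^{-1}$ is H\"older by \eqref{holder}. Also, $D_c\phi$ conjugates the center derivative of $f$ to an isometry. Thus $\kappa=0$ implies (2), (3), and (5), and hence (1) and (4).

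Each of (1) and (3) implies $\kappa=0$, and it remains to check that (4) does. Let $h$ be a lift of a conjugacy from $f$ to $L$, let $y=g_{u,s}x$, and let $w=h(y)-h(x)$. By uniform continuity, $h$ maps stable and unstable leaves into the linear ones, so $w\in E^s\oplus E^u$. Since $H^s$ and $H^u$ agree at $x$ and $y$, the distance $|f^nx-f^ny|$ grows at most linearly in $|n|$. Then so does $|L^nw|$, and hence $w\in E^c$. Thus $w=0$ and $y=x$. \QED

\section{Proof of Proposition \ref{coordinate}}

We obtain $\phi$ by averaging, in the spirit of Herman \cite{H}. For $R\ge2$ with $R^3\kappa\le1$, let $\phi_R(x)$ be the average of $\pi^c(T_uT_sx)$ over $|u|\le R$ and $|s|\le R$. Then $\phi_R-\pi^c$ is continuous and periodic.

\subsection{Almost invariance of the averages}
We claim that
\begin{equation}\label{almost}
[\phi_R]_r\le CR^a\qquad\text{and}\qquad \|\phi_R\circ T_v-\phi_R\|_0\le CR^{-1/2}\quad\text{for }|v|\le1.
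\end{equation}
The first bound follows from \eqref{growth} if $\gamma$ is small. For $v\in E^s$, composition with $T_v$ shifts the ball over which $s$ is averaged. By \eqref{growth} this changes the average by at most $CR^{-1}\log R$.

For $v\in E^u$, the same reasoning applies once $T_uT_sT_vx$ is replaced by $T_{u+v}T_sx$. To estimate the error, divide $s$ into at most $R+1$ steps of length at most one, and move $T_v$ past them one at a time. Each interchange displaces the point by at most $C\kappa$ along a center leaf, and the remaining maps magnify this by at most $CR^{2\gamma}$. The total error is at most $CR^2\kappa\le C/R$, which proves \eqref{almost}.

\begin{lemma}\label{poincare}
Suppose that $[\phi_R-\pi^c]_1\le1/2$. If a periodic function $\psi$ satisfies the two bounds \eqref{almost} in place of $\phi_R$, then $\osc\psi+[\psi]_3\le CR^{-a}$.
\end{lemma}

\begin{proof}
Let $\Phi_R=H^s+\phi_R+H^u$ and $\rho=R^{-4a}$, so that $\rho^{-2d}R^{-1/2}=\rho$. Take any $x$ and $y$. By \eqref{dense}, after an integer translation of $y$ we have $\Phi_R(y)-\Phi_R(x)=s+w+u$, where $w\in E^c$, $\,|s|,|w|\le\rho$, and $|u|\le C\rho^{-2d}$. The point $z=T_sT_ux$ lies in $W^c(y)$ and is reached from $x$ in at most $C\rho^{-2d}$ unit steps. Hence both $\phi_R$ and $\psi$ change by at most $C\rho$ from $x$ to $z$. It follows that $|\phi_R(z)-\phi_R(y)|\le C\rho$, and so $|z-y|\le C\rho$. Thus $|\psi(x)-\psi(y)|\le CR^a\rho=CR^{-3a}$. As $r\ge6$, interpolation gives $[\psi]_3\le CR^{-a}$.
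\end{proof}

\subsection{Convergence of the averages}
Suppose that $[\phi_R-\pi^c]_3\le1/2$. Then the lemma applies to $\phi_R\circ f-L\phi_R$, since $fT_v=T_{Lv}f$. It also applies to $\phi_{2R}-\phi_R$ if $(2R)^3\kappa\le1$.

Fix $R_0$ so large that $C\sum_{j\ge0}(2^jR_0)^{-a}\le1/4$ for the resulting constant $C$. Then shrink the neighborhood so that $R_0^3\kappa\le1$ and $[\phi_{R_0}-\pi^c]_3\le1/4$. This is possible by interpolation, as $\phi_{R_0}\to\pi^c$ uniformly when $f\to L$. By induction, $[\phi_R-\pi^c]_3\le1/2$ for all $R=2^jR_0$ with $R^3\kappa\le1$.

If $\kappa>0$, let $\phi=\phi_R$ for the largest such $R$. Then $R^{-a}\le C\e$. The estimate for $\phi\circ T_v-\phi$ follows from \eqref{almost} by interpolation. The estimate for $\phi\circ f-L\phi$ follows from the lemma, up to an additive constant. We remove this constant by adding a constant to $\phi$, using that $L-\Id$ is invertible.

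If $\kappa=0$, the maps $\phi_R-\phi_R(0)$ converge uniformly along $R=2^jR_0$, together with three center derivatives. The limit $\phi$ is invariant under all $T_v$, and $\phi\circ f-L\phi$ is constant. We remove the constant as before. \QED

\section{Proof of Proposition \ref{thin}}

We may assume that $\kappa>0$. Fix $x$, and let $B(\rho)$ be the ball of radius $\rho$ centered at $x$. For $y\in B(1/2)$ define
$$
\psi(y)=\pi^c(T_{-u}T_{-s}y-x),\quad\text{where } u=H^u(y)-H^u(x),\ \ s=H^s(y)-H^s(x).
$$
This function is constant along $W^s$ and uniformly $C^r$ along $W^c$. Interchanging $T_{-u}$ and $T_{-s}$ shows that along each leaf of $W^u$ it is within $C\kappa$ of a constant. We will approximate $\psi$ by polynomials down to the scale $\kappa^{1/r}$. This is a truncated form of Journ\'e's lemma \cite{J}, and we give a direct proof.

\subsection{Approximation by polynomials}
Let $\eta$ bound the slopes of the leaves of $W^s$, $W^c$, and $W^u$. A {\em $\rho$-plaque} is the part of such a leaf $W^*(y)$, $y\in B(\rho/2)$, which lies over the ball of radius $\rho/4$ around $\pi^*y$. Polynomials on a plaque are taken in the coordinate $\pi^*$.

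\begin{lemma}\label{step}
Suppose that $|\chi|\le A$ on $B(\rho)$, and that on every $\rho$-plaque $\chi$ is within $A'$ of a polynomial of degree less than $r$. Then there is a polynomial $Q$ of degree less than $r$ such that $|Q|\le CA$ on $B(\rho)$ and
$$
|\chi-Q|\le C(\vartheta^r+\eta)A+CA'\quad\text{on }B(\vartheta\rho),\quad\text{for all }0<\vartheta<c.
$$
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$. The polynomials on the plaques are bounded by $A+A'$, and hence are $C(A+A')$-Lipschitz. Using the paths from (a), we get
$$
|\chi(y)-\chi(y')|\le C(A+A')|y-y'|+6A'
$$
in a ball of fixed radius around $x$. Near $y$, the plane $y+E^*$ is $\eta$-close to the plaque through $y$. Take linear coordinates centered at $x$ and adapted to the splitting, and a small cube of fixed size around $x$. Then on each segment in the cube parallel to an axis, $\chi$ is within $C(\eta A+A')$ of a polynomial of degree less than $r$.

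Let $I_j$ be Lagrange interpolation in the $j$-th variable at $r$ fixed nodes. These operators are bounded in the sup norm on the cube, so $|\chi-I_j\chi|\le C(\eta A+A')$. The same bound then holds for
$$
\chi-I_1\cdots I_d\chi=\sum_j I_1\cdots I_{j-1}(\chi-I_j\chi).
$$
The polynomial $I_1\cdots I_d\chi$ has coefficients at most $CA$. We obtain $Q$ by dropping its terms of degree at least $r$, which are bounded by $C\vartheta^rA$ on $B(\vartheta)$.
\end{proof}

Fix $\vartheta<c$ with $2C\vartheta^{1/2}\le1$ for the constants in the lemma, and shrink the neighborhood so that $\eta\le\vartheta^r$. Let $\rho_k=\vartheta^k/2$. Starting with $P_0=0$, we construct polynomials $P_k$ in $y-x$ of degree less than $r$. Let $M_k$ be one plus the largest norm of a coefficient of $P_k$, and let
$$
A_k=\rho_k^{1/2-r}\sup_{B(\rho_k)}|\psi-P_k|.
$$
As long as $\rho_k^r\ge\kappa$, Taylor's formula shows that the lemma applies to $\chi=\psi-P_k$ with $A'=CM_k\rho_k^r$. Setting $P_{k+1}=P_k+Q$, we obtain
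$$
A_{k+1}\le A_k+C\rho_k^{1/2}M_k,\qquad M_{k+1}\le M_k+C\rho_k^{1/2}A_k .
$$
Since $\sum\rho_k^{1/2}<\infty$, the numbers $A_k+M_k$ are uniformly bounded. We stop at the last $k$ with $\rho_k^r\ge\kappa$. This gives a radius $\rho$ with $\kappa^{1/r}\le\rho\le C\kappa^{1/r}$ and a polynomial $P$ with bounded coefficients such that
\begin{equation}\label{poly}
|\psi-P|\le C\rho^{r-1/2}\quad\text{on }B(\rho).
\end{equation}

\subsection{Small and thin quadrilaterals}
A function $w$ on a ball of radius $\rho/4$ satisfies $|Dw|\le C(\rho^{-1}\osc w+\rho^{r-1}\|D^rw\|_0)$. Hence by \eqref{poly} the derivatives of $P$ along $W^s$ and $W^u$ are at most $C\rho^{r-3/2}\le CK$ in $B(\rho/2)$. On the center plaque through $x$ we have $\psi(y)=\pi^c(y-x)$, and so there $\|D_cP-\Id\|\le CK\le1/2$.

The path with four legs from $x$ to $g_{u,s}x$ has length $l\le C(|u|+|s|)^{\alpha_0}$ by \eqref{holder}. If $l\le\rho/8$, then $P$ changes along it by at most $CKl$, and hence $|g_{u,s}x-x|\le CKl$. If $l>\rho/8$, the same bound holds because $\kappa\le K\rho$. Therefore
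\begin{equation}\label{small}
|g_{u,s}x-x|\le CK(|u|+|s|)^{\alpha_0}.
\end{equation}

Suppose now that $0<t=|u|\le|s|\le1$; the other case is symmetric. Take the largest $n$ with $\|L\|^n\le t^{-1/2}$. Then $L^nu$ and $L^ns$ have norm at most $\min(1,Ct^b)$, where $b=b(L)\in(0,1/2]$. If the neighborhood is small, $f^{-n}$ is $Ct^{-b\alpha_0/2}$-Lipschitz on center leaves. Since $g_{u,s}=f^{-n}g_{L^nu,L^ns}f^n$, the proposition follows from \eqref{small} with $\alpha=b\alpha_0/2$. \QED

\section{Proof of Proposition \ref{gap}}\label{gap proof}

Suppose that $\kappa>0$. Fix $|u|,|s|\le1$ and write
$$
F=\Phi f\Phi^{-1},\qquad t_v=\Phi T_v\Phi^{-1},\qquad g=\Phi g_{u,s}\Phi^{-1}=\Id+\omega,
$$
where $\omega:\T^d\to E^c$. In these coordinates the center leaves are the planes parallel to $E^c$. By Proposition \ref{coordinate}, for $|v|\le1$,
\begin{equation}\label{near}
t_v(x)=x+v+O(\e),\qquad D_ct_v=\Id+O(\e),\qquad D_cF=L|_{E^c}+O(\e),
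\end{equation}
and the first error term lies in $E^c$. Our goal is to show that $\|\omega\|_0\le CK\e^{\delta'}$.

\subsection{Regularity of $\omega$}
Interpolation gives $[\pi^cg_{u,s}-\pi^c]_2\le CK$. Since $[\phi-\pi^c]_3\le1/2$, it follows that
$$
\|\omega\|_0\le C\kappa\qquad\text{and}\qquad[\omega]_2\le CK.
$$
Let $v\in E^s\cup E^u$ and $|v|\le1$. The map $T_v$ commutes with two of the four factors of $g_{u,s}$. By Proposition \ref{thin}, it commutes with the other two up to a center displacement $CK|v|^\alpha$. Hence $|g(t_vx)-t_v(gx)|\le CK|v|^\alpha$. By \eqref{near},
$$
g(t_vx)=t_vx+\omega(x+v)+O(K\e),\qquad t_v(gx)=t_vx+\omega(x)+O(\kappa\e).
$$
It follows that $|\omega(x+w)-\omega(x)|\le CK(|w|+\e)^\alpha$ for all $x,w\in\R^d$. Interpolation applied to $\omega(\cdot+w)-\omega$ gives the same bound for $D_c\omega$ with exponent $\beta=\alpha/2$. It also shows that $D_c\omega$ is continuous, since $\omega$ is.

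We call a continuous function $\psi$ on $\T^d$ {\em $A$-regular} if
$$
\|\psi\|_0\le A\qquad\text{and}\qquad|\psi(x)-\psi(y)|\le A(|x-y|+\e)^\beta .
$$
Thus $\omega$ and $D_c\omega$ are $CK$-regular. The Fej\'er mean $S_M\psi$ of order $M\le1/\e$ of an $A$-regular function satisfies
\begin{equation}\label{fejer}
\|\psi-S_M\psi\|_0\le CAM^{-\beta}.
\end{equation}

\subsection{A measure on the projective bundle}
The center derivatives of the maps $T_v$ are continuous invariant holonomies for the center derivative of $f$. So Lemma \ref{IP} gives a family $\sigma$. The image of the volume under $\Phi$ may be singular, but we can replace it by Lebesgue measure as follows.

Let $p:\R^d\to W^c(0)$ be the projection along $W^s$ to $W^{cu}(0)$ followed by the projection along $W^u$. Since $W^s$ is absolutely continuous and (c) holds, a Borel set $Y\subset W^c(0)$ is null in the leaf if and only if $p^{-1}Y$ has zero volume. Both $p$ and $\phi$ are diffeomorphisms on each center leaf. So by Fubini's theorem this is also equivalent to $\Phi(p^{-1}Y)$ being Lebesgue null. The family $\sigma$ is determined by its restriction to $W^c(0)$. The sets where it is defined, where it is nonzero, and where it is $Df$-equivariant are all unions of fibers of $p$.

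Therefore, transporting $\sigma$ by $\Phi$ and $D_c\phi$, we obtain a Lebesgue measurable family $\sigma_x$ of measures on $\PP=\PP(E^c)$. It is nonzero on a set of positive Lebesgue measure, and it is a.e.\ equivariant under the center derivatives of $F$, $t_v$, and $g$. Let $m$ be the probability measure on $\T^d\times\PP$ proportional to $d\sigma_x\,dx$, and let $\nu$ be its projection to $\PP$.

Each map $G=F,t_v,g$ induces a volume-preserving affine map of $\R^d/E^c$. So its Jacobian is $|\det D_cG|$, and for every continuous $\Psi$,
\begin{equation}\label{invariance}
\int\Psi\,dm=\int\Psi\big(Gx,\,D_cG(x)\xi\big)\,|\det D_cG(x)|\,dm(x,\xi).
\end{equation}
Let $\zeta$ be a $C^1$ function on $\PP$. Taking $G=F$ and $\Psi=\zeta$, we get
\begin{equation}\label{L inv}
|\nu(\zeta\circ L-\zeta)|\le C\e\|\zeta\|_{C^1}.
\end{equation}
For $n\ne0$, by \eqref{dioph} there is $v\in E^u$ with $|v|\le1$ and $|1-e_n(v)|\ge c|n|^{-d}$. Taking $G=t_v$ and $\Psi=e_n\zeta$, we get
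$$
\Big|\int e_n\zeta\,dm\Big|\le C\e|n|^{d+1}\|\zeta\|_{C^1}.
$$
Combining this with \eqref{fejer} for $M=\lfloor\e^{-1/(2d+2)}\rfloor$, we see that $m$ is close to a product. Namely, for every $A$-regular $\psi$,
\begin{equation}\label{product}
\Big|\int\psi\zeta\,dm-\nu(\zeta)\int\psi\,dx\Big|\le CA\e^\delta\|\zeta\|_{C^1},\qquad\delta=\frac\beta{2d+2}.
\end{equation}

\subsection{Nonzero Fourier coefficients of $\omega$}
For an endomorphism $Y$ of $E^c$, let $X_Y$ be the vector field on $\PP$ which generates the action of $e^{tY}$. We write $w\otimes\ell$ for the map $\xi\mapsto\ell(\xi)w$. The Fourier coefficients of $D_c\omega$ have rank one, which makes the following lemma applicable.

\begin{lemma}\label{rank one}
Let $\nu$ be any probability measure on $\PP$, let $w\in E^c$ be a unit vector, and let $\ell=n|_{E^c}$ with $0\ne n\in\Z^d$. Then
$$
\sup_{\|\zeta\|_{C^2}\le1}\big(\,|\nu(\zeta\circ L-\zeta)|+|\nu(X_{w\otimes\ell}\,\zeta)|\,\big)\ge c\,|n|^{-5d}.
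$$
\end{lemma}

\begin{proof}
Fix a functional $\ell_0$ on $E^c$ which has norm one on each plane $\Pi_j$. We first show that for $\ell=\ell_0$ the left side is bounded below. It is lower semicontinuous in $(\nu,w)$, so by compactness it suffices to show that it does not vanish.

If it vanishes, $\nu$ is invariant under $L$ and under the flow of $X_{w\otimes\ell_0}$. This flow has the form $\xi\mapsto\xi+\tau(t)\ell_0(\xi)w$ with $\tau$ strictly increasing. Its recurrent points in $\PP$ lie in the closed set $\PP(\ker\ell_0)\cup\{[w]\}$, and hence so does the support of $\nu$. Take $[\xi]$ in the support. The points $[L^j\xi]$ also lie in the support, and they are distinct because $L$ is ergodic. So $\ell_0(L^j\xi)=0$ for all large $j$, and $\ell_0$ vanishes on a nonzero invariant subspace of $E^c$. As the eigenvalues are simple, this subspace contains one of the planes, which is a contradiction.

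For $\ell=n|_{E^c}$, write $\ell=\ell_0\circ\Delta$, where $\Delta$ acts on each $\Pi_j$ by a rotation and a dilation. Then $\Delta$ commutes with $L$, and $\|\Delta^{\pm1}\|\le C|n|^d$ by \eqref{dioph}. We have
$$
\Delta(w\otimes\ell)\Delta^{-1}=\Delta w\otimes\ell_0,\quad |\Delta w|\ge c|n|^{-d},\quad \|\zeta\circ\Delta\|_{C^2}\le C|n|^{4d}\|\zeta\|_{C^2}.
$$
It remains to apply the first part to $\Delta_*\nu$ and $\Delta w/|\Delta w|$.
\end{proof}

Let $n\ne0$, and let $\zeta$ be real with $\|\zeta\|_{C^2}\le1$. We apply \eqref{invariance} to $G=g$ and $\Psi=e_{-n}\zeta$, and expand to first order in $\omega$:
$$
\int\Big(\dv_c(e_{-n}\omega)\,\zeta+e_{-n}\,X_{D_c\omega}\,\zeta\Big)\,dm=O(|n|^2K^2).
$$
Here $\dv_c$ is the divergence along $E^c$. The function $\dv_c(e_{-n}\omega)$ and the entries of $e_{-n}D_c\omega$ are $C|n|^2K$-regular. Their integrals over $\T^d$ are $0$ and the entries of $2\pi i\,\hat\omega(n)\otimes n|_{E^c}$, respectively. Since $K\le\e^\delta$, estimate \eqref{product} gives
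$$
|\nu(X_{w\otimes n|_{E^c}}\,\zeta)|\le C|n|^2K\e^\delta\qquad\text{for }w=\operatorname{Re}\hat\omega(n)\text{ and }w=\operatorname{Im}\hat\omega(n).
$$
Now let $M=\lfloor\e^{-\delta/(6d+3)}\rfloor$. For $|n|\le CM$, the bound \eqref{L inv} is less than half of the lower bound in Lemma \ref{rank one}, provided that $\kappa$ is small. So the lemma yields $|\hat\omega(n)|\le C|n|^{5d+2}K\e^\delta$ for these $n\ne0$. Summing over $n$ and using \eqref{fejer}, we obtain
\begin{equation}\label{nonzero}
\|\omega-\hat\omega(0)\|_0\le CK\big(\e^\delta M^{6d+2}+M^{-\beta}\big)\le CK\e^{\delta'},\qquad\delta'=\frac{\beta\delta}{6d+3}.
\end{equation}

\subsection{The mean of $\omega$}
Let $k=\lceil\kappa^{-2}\rceil$. Raising the identity $t_{-s}t_{-u}t_s=g\,t_{-u}$ to the power $k$ gives
\begin{equation}\label{long}
t_{-s}\,t_{-ku}\,t_s\,t_{ku}=g\circ(t_{-u}\,g\,t_u)\circ\dots\circ(t_{-(k-1)u}\,g\,t_{(k-1)u}).
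\end{equation}
For $v\in E^u$ with $|v|\le k$, write $t_v=F^jt_{L^{-j}v}F^{-j}$, where $|L^{-j}v|\le1$ and $j\le C\log k$. Since $L|_{E^c}$ is an isometry, \eqref{near} implies
$$
\|D_ct_v-\Id\|\le C\e\log k\le C\e^{1/2}.
$$
Together with \eqref{nonzero}, this shows that each factor on the right of \eqref{long} moves every point by $\hat\omega(0)+O(K\e^{\delta'})$. By \eqref{growth}, the left side moves points by at most $C\log k$. Hence
$$
|\hat\omega(0)|\le CK\e^{\delta'}+Ck^{-1}\log k\le CK\e^{\delta'}.
$$

Thus $\|\omega\|_0\le CK\e^{\delta'}$. The map $\Phi$ is uniformly bi-Lipschitz on center leaves, so taking the supremum over $u$ and $s$ we obtain
$$
\kappa\le C\,\kappa^{1-2/r+a\delta'/3}.
$$
The exponents $a$ and $\delta'$ do not depend on $r$, and we choose $r>12/(a\delta')$. Then $1\le C\kappa^{a\delta'/6}$, which is impossible if $f$ is close enough to $L$. This proves the proposition and completes the proof of Theorem \ref{center}. \QED

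\section{Proof of Theorem \ref{main}}

The largest and the smallest center exponents of $f$ both have zero average, so they coincide a.e. By Theorem \ref{center} and its proof, we have a conjugacy $H$ which is a uniformly $C^3$ diffeomorphism along $W^c$ and satisfies $H(T_vx)=H(x)+v$. By Pesin's formula, the invariant volume $\mu$ has entropy $h_{top}(L)$. Lebesgue measure is the only measure of maximal entropy for $L$ \cite{B}, so it equals $H_*\mu$. In particular, $f$ is ergodic.

We will show that $H$ is uniformly $C^{1+}$ along $W^u$, where $C^{1+}$ stands for $C^{1+\text{H\"older}}$. We use the induction over Lyapunov foliations from \cite{G,GKS20}. In this section constants may depend on $f$.

Let $E^u=E_1\oplus\dots\oplus E_l$ be the splitting by the moduli $\lambda_1<\dots<\lambda_l$ of the eigenvalues. It persists for $f$ as a H\"older splitting $\E_1\oplus\dots\oplus\E_l$. Its fast and slow parts are tangent to invariant foliations $W_{\ge i}$ and $W_{\le i}$, and $\E_i$ is tangent to $W_i=W_{\ge i}\cap W_{\le i}$. Their leaves are uniformly $C^{1+}$ graphs over the corresponding subspaces, and $W_{\ge i+1}$ is a uniformly $C^1$ foliation inside the leaves of $W_{\ge i}$; see \cite{HPS} and \cite[Section 2]{GKS20}. The map $H$ takes $W_{\le i}$ to the corresponding linear foliation. Indeed, as in (b), the leaves of $W_{\le i}$ are the fibers in $W^u$ of the projection of $H$ to $E_{i+1}\oplus\dots\oplus E_l$.

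\begin{proposition}\label{block}
Suppose that $H$ takes $W_{\ge i}$ to the corresponding linear foliation. Then $H$ is a uniformly $C^{1+}$ diffeomorphism along $W_i$, and it takes $W_{\ge i+1}$ to the corresponding linear foliation.
\end{proposition}

The assumption holds for $i=1$, and hence for all $i$. The same argument applies to $f^{-1}$. Journ\'e's lemma \cite{J} states that a map which is uniformly $C^{1+}$ along two transverse continuous foliations with uniformly $C^{1+}$ leaves is $C^{1+}$. We apply it successively in the leaves of $W_{\ge l-1},\dots,W_{\ge1}=W^u$, likewise for $W^s$, then in the leaves of $W^{cu}$, and then on $\T^d$. We conclude that $H$ is $C^{1+}$. Its derivative maps each invariant sub-bundle isomorphically to the corresponding subspace, so $H$ is a diffeomorphism. Finally, by \cite[Theorem 1.3]{KSW}, a $C^{1+}$ conjugacy between a $C^\infty$ diffeomorphism and an irreducible ergodic partially hyperbolic automorphism is $C^\infty$. So it remains to prove the proposition.

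There is no bound on $\dim E_i$. As in the work of Wang on periodic data \cite{W}, we first treat a conformal part of the block and then use irreducibility. We carry out the second step using affine structures on the leaves.

\subsection{Affine charts on the leaves of $W_i$}
Under the assumption of the proposition, $H$ takes the leaves of $W_i$ to the planes parallel to $E_i$. The cocycle $Df|_{\E_i}$ is H\"older and close to conformal. Hence it has stable and unstable holonomies \cite{ASV}. With $\E_i$ trivialized by the projection to $E_i$, the holonomy from $x$ to $y$ is the limit of $(D_yf^n|_{\E_i})^{-1}D_xf^n|_{\E_i}$ as $n\to\infty$ or $n\to-\infty$.

By \cite[Theorem 4.6]{K}, there is a continuous family of uniformly $C^{1+}$ diffeomorphisms $\NF_x:W_i(x)\to\E_i(x)$ with
$$
\NF_x(x)=0,\qquad D_x\NF_x=\Id,\qquad \NF_{fx}\circ f=Df\circ\NF_x .
$$
Differentiating $\NF_x=Df^n\circ\NF_{f^{-n}x}\circ f^{-n}$ and letting $n\to\infty$ shows that $D_y\NF_x$ is the unstable holonomy from $y$ to $x$. In particular, the transition maps $\NF_x\circ\NF_y^{-1}$ are affine.

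For $s\in E^s$, the map $T_s:W_i(x)\to W_i(T_sx)$ is $C^1$, and its derivative is the stable holonomy. To see this, let $p_n:W_i(f^nx)\to W_i(f^nT_sx)$ be the map which preserves the $E_i$ coordinate. For $y\in W_i(x)$, the first $n$ iterates of $f^{-n}p_nf^ny$ and of $T_sy$ stay within $C\theta^n$ of each other, for a fixed $\theta<1$. As the cocycle is H\"older and close to conformal, the maps $f^{-n}p_nf^n$ converge uniformly to $T_s$, and their derivatives converge uniformly to the holonomy.

For $z=H(x)$, define a homeomorphism
$$
q_z:E_i\to\E_i(x),\qquad q_z(t)=\NF_x(H^{-1}(z+t)).
$$
It depends continuously on $z\in\T^d$ and satisfies
\begin{equation}\label{charts}
q_{Lz}\circ L=Df\circ q_z,\qquad q_z(t+t')=q_z(t)+U(z,t)\,q_{z+t}(t'),
\end{equation}
where $U(z,t)$ is an unstable holonomy. For $s\in E^s$, the map $q_{z+s}\circ q_z^{-1}$ is a $C^1$ diffeomorphism whose derivative at each point is a composition of three holonomies. We will show that every $q_z$ is linear, which gives the first assertion of the proposition.

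\subsection{An invariant linear foliation}
The exponents of $Df|_{\E_i}$ coincide a.e., so Lemma \ref{IP} gives a family of probability measures $\sigma_z$. The orbits of $GL(E_i)$ on the probability measures on $\PP(E_i)$ are locally closed \cite[Section 3.2]{Z}. So by ergodicity there are a measure $\nu$ and a measurable family of isomorphisms $B_z:E_i\to\E_i(H^{-1}z)$ with $\sigma_z=(B_z)_*\nu$ a.e. Let $S\subset GL(E_i)$ be the stabilizer of $\nu$.

Let $k\ge1$ be the least dimension of a subspace of positive $\nu$-measure. Finitely many $k$-dimensional subspaces $F_j$ have maximal measure, and $S$ permutes them. Proper subspaces of $F_j$ have measure zero. By Furstenberg's lemma \cite[Section 3.2]{Z}, the stabilizer of $F_j$ in $S$ therefore has relatively compact image in $PGL(F_j)$. Hence the spaces $F_j$ carry conformal structures preserved by $S$.

Let $\G$ be the group of homeomorphisms of $E_i$ which permute the foliations parallel to the $F_j$ and, if $k\ge2$, map leaves to leaves by similarities. It is a closed subgroup of the Polish group $\operatorname{Homeo}(E_i)$. It contains every $C^1$ diffeomorphism whose derivative is everywhere in $S$, because conformal diffeomorphisms of $\R^k$, $k\ge2$, are similarities.

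Put $b_z=B_z^{-1}q_z$. By holonomy invariance of $\sigma$, for each $s\in E^s$ we have $\G b_{z+s}=\G b_z$ for a.e.\ $z$. The space of cosets is countably separated, and $E^s$ acts ergodically on $\T^d$. So $\G b_z$ equals a fixed coset $\G b$ for a.e.\ $z$. Now \eqref{charts} shows that $b$ conjugates $L|_{E_i}$ and all translations of $E_i$ into $\G$.

The translations form a divisible group, so they preserve the preimage under $b$ of each of the foliations. Such a preimage therefore consists of the cosets of a closed connected subgroup, that is, of a $k$-dimensional subspace. These subspaces are permuted by $L$. Let $V$ be one of them, and take $p\ge1$ with $L^pV=V$. For a.e.\ $z$, and by continuity for all $z$, the set $q_z(V)$ is a subspace and $q_z$ maps cosets of $V$ onto cosets of $q_z(V)$.

\subsection{The charts are linear on $V$}
Suppose that $k\ge2$. For a.e.\ $z$, the map $q_z$ conjugates the translations of $V$ to a simply transitive abelian group of similarities of $q_z(V)$. Similarities without fixed points are isometries. An isometry which commutes with a transitive group of isometries has constant displacement, and so is a translation. Hence $q_z|_V$ is linear for a.e.\ $z$, and then for all $z$.

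Suppose that $k=1$. Doubling $p$ if necessary, we may assume that $L^p$ acts on $V=\R e$ as multiplication by $\lambda=\lambda_i^p$. Consider the increasing function $l_z(t)=\operatorname{sign}(t)\,|q_z(te)|$, and let $J_n(z)$ be the norm of $Df^{pn}$ on $q_z(V)$. Then
\begin{equation}\label{length}
l_{L^{pn}z}(t)=J_n(z)\,l_z(\lambda^{-n}t)\qquad\text{and}\qquad\int\log J_n\,dz=n\log\lambda,
\end{equation}
where the second equality is the assumption on the exponents. So the integral of $Y_n(z)=\log(\lambda^nl_z(\lambda^{-n}))$ does not depend on $n$.

For $0<t\le1$, the number $l_z(t)$ is uniformly comparable to the length of the curve $H^{-1}[z,z+te]$. The integral of this length over $z$ is additive in $t$, and hence proportional to $t$. Thus $\int e^{Y_n}dz\le C$, and therefore $\int|Y_n|\,dz\le C$.

Monotone functions are differentiable a.e. So by \eqref{charts} and Fubini's theorem, $l_z'(0)$ exists for a.e.\ $z$. It is positive a.e.\ by Fatou's lemma applied to $|Y_n|$. For such $z$, \eqref{length} gives $l_{L^{pn}z}(t)/l_{L^{pn}z}(1)\to t$. Choosing $z$ with dense forward orbit under $L^p$, we conclude by continuity that $l_z(t)=t\,l_z(1)$ for all $z$. So $q_z|_V$ is linear in this case too.

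\subsection{The charts are linear on $E_i$}
Let $t\in E_i$ and $v\in V$. The vector $q_z(t+v)-q_z(t)$ lies in $q_z(V)$, and by \eqref{charts} it is linear in $v$. So it equals $q_z(M(z,t)v)$ for a continuous function $M$ with values in $GL(V)$. We have $M(z,0)=\Id$ and $M(L^pz,L^pt)=L^pM(z,t)L^{-p}$. As $L$ is conformal on $E_i$, the norm $\|M-\Id\|$ is constant along orbits. Iterating backward gives $M=\Id$.

Thus $q_z(t+v)=q_z(t)+q_z(v)$, and \eqref{charts} yields $q_z=U(z,v)\,q_{z+v}$. Consider the set of $w\in\R^d$ such that $q_{z+w}\circ q_z^{-1}$ is linear for all $z$. It is a closed $L$-invariant subgroup containing $\Z^d$ and $V$. By \eqref{dioph}, it is all of $\R^d$.

By \eqref{charts} again, $q_0$ now conjugates the translations of $E_i$ to affine maps. As in \cite{GKS23}, we use that a continuous homomorphism of Lie groups is smooth. It follows that the orbit map $q_0$ is a smooth bijection of constant rank, and so a diffeomorphism. The map $(D_0q_0)^{-1}q_0$ is tangent to the identity at $0$ and commutes with the conformal expansion $L|_{E_i}$, so it is the identity. Hence $q_0$, and then every $q_z$, is linear.

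\subsection{The fast foliation is mapped to the linear one}
Let $\W=H(W_{\ge i+1})$. For $z'\in\W(z)$, the holonomy of $\W$ from $z+E_i$ to $z'+E_i$ is $C^1$, since $H$ is $C^1$ along $W_i$. Its derivative $D(z,z')$ at $z$ satisfies $D(Lz,Lz')=LD(z,z')L^{-1}$, and it tends to $\Id$ uniformly as $z'\to z$. Conformality and backward iteration give $D=\Id$. So these holonomies are translations, which means that $\W$ is invariant under translations by $E_i$.

Since $E_i+\Z^d$ is dense, $\W$ is invariant under all translations. Thus $\W(0)$ is a closed connected subgroup, and hence an $L$-invariant subspace. It is complementary to $E_i$ in $E_i\oplus\dots\oplus E_l$, so it equals $E_{i+1}\oplus\dots\oplus E_l$. This completes the proofs of Proposition \ref{block} and Theorem \ref{main}. \QED

\section{Proof of Proposition \ref{reducible}}\label{reducible proof}

We use a skew product of the type introduced by de la Llave \cite{dlL}. Since $L$ is reducible, it has a proper rational invariant subspace $V$ containing a vector $0\ne w\in E^c$. Take $0\ne n\in\Z^d$ which vanishes on $V$, and for small $t\ne0$ set
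$$
f(x)=Lx+2t\cos(2\pi n(x))\,w .
$$
The derivative $Df$ preserves $V$ and agrees with $L$ on $V$ and on $\R^d/V$. Hence $f$ preserves Lebesgue measure and has the Lyapunov exponents of $L$.

Suppose that $h\circ f=L\circ h$ for a homeomorphism $h$. Composing $h$ with an automorphism which commutes with $L$, we may assume that it lifts to $\Id+\psi$ with $\psi$ periodic. Then $L\psi-\psi\circ f$ differs from $t(e_n+e_{-n})w$ by a constant. The functionals $\pm nL^j$, $j\in\Z$, are distinct by ergodicity, and $e_{nL^j}\circ f=e_{nL^{j+1}}$. So the coefficients $c_j=\hat\psi(nL^j)$ satisfy
$$
Lc_0-c_{-1}=tw\qquad\text{and}\qquad Lc_j=c_{j-1}\quad\text{for }j\ne0.
$$
They tend to zero as $j\to\pm\infty$. Hence $c_0$ and $c_{-1}$ lie in the complexifications of $E^u$ and $E^s$, respectively. This contradicts $0\ne w\in E^c$. \QED

\end{document}
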